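\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ang}[1]{\langle#1\rangle}

\title{Oblique interactions of internal gravity-capillary solitary waves in finite depth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We construct steady solutions of the three-dimensional Euler equations for two fluid layers, with gravity and strong interfacial tension, in which any number $N$ of plane solitary waves meet at small angles. The solutions are defined on the whole horizontal plane and have $2N$ arms, so they are neither localized nor periodic in any direction. For $N=2$ they are X-shaped and describe the regular reflection of a solitary wave at a wall. The solitary waves need not be small, and surface waves are included. The crests follow an arbitrary trajectory of the Toda lattice, and every arm converges to an oblique travelling wave. We regard the coordinate along the crests as time. Since there is no spectral gap, the center-manifold theorem is replaced by a nonlocal reduction, and the reduced system is controlled by localized conservation laws.
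\end{abstract}

\section{Introduction}
\subsection{Internal waves}
Two immiscible perfect fluids fill the space between a horizontal bottom and a horizontal lid. The upper fluid has density $\rho_1$ and undisturbed depth $h_1$, the lower one has density $\rho_2>\rho_1$ and depth $h_2$, and the interface $y=\eta(x,z)$ carries a tension $\sigma_0$. We look for irrotational motions that are steady in a frame moving with speed $c_0$ along the $x$-axis. With $h_1$ and $c_0$ as units, the velocity potentials satisfy
\begin{equation}\label{eq1}
\Delta\phi_1=0\quad\text{for }\eta<y<1,\qquad \Delta\phi_2=0\quad\text{for }-h<y<\eta,
\end{equation}
with $\phi_{1y}=0$ on $y=1$ and $\phi_{2y}=0$ on $y=-h$. On the interface,
\begin{gather}
\phi_{iy}=-\eta_x+\eta_x\phi_{ix}+\eta_z\phi_{iz},\qquad i=1,2,\\
\Big(\tfrac12|\nabla\phi_2|^2-\phi_{2x}\Big)-\rho\Big(\tfrac12|\nabla\phi_1|^2-\phi_{1x}\Big)+\alpha\eta
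=\beta\operatorname{div}\frac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}}.\label{eq3}
\end{gather}
Here $\rho=\rho_1/\rho_2$, $h=h_2/h_1$, $\alpha=g_0h_1(1-\rho)/c_0^2$ and $\beta=\sigma_0/(h_1\rho_2c_0^2)$, where $g_0$ is the acceleration of gravity. We allow $\rho=0$. The upper layer is then omitted throughout, and we have the problem of surface waves.

A plane solitary wave has a straight crest and decays away from it. The question of this paper is whether several such waves, with different directions, can meet in an exact solution of \eqref{eq1}--\eqref{eq3}.

\subsection{Previous work on surface waves}
X-shaped patterns of solitary waves are a common sight on flat beaches \cite{AB}. Their asymptotic theory is due to Miles \cite{Miles}, and the Kadomtsev--Petviashvili equations have explicit solutions with $N$ line solitons \cite{Satsuma}. Haragus-Courcelle and Pego \cite{HP} approached steady oblique interactions through spatial dynamics, the method of Kirchg\"assner \cite{K} in which a horizontal coordinate serves as time.

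The existence theory for the Euler equations concerns two other classes of waves. The first consists of waves that are periodic in some direction. It contains doubly periodic waves \cite{CN}, for which there is now a global theory \cite{HTW}, the waves of Groves and Mielke \cite{GM}, the oblique travelling waves of Groves and Haragus \cite{GH}, and solitary waves with a periodically modulated crest \cite{GHS}. The second class consists of fully localized waves, which exist with surface tension \cite{GS,BGW,Gui} and do not exist without it \cite{LN}. In the two-dimensional time-dependent problem, Ming, Rousset and Tzvetkov \cite{MRT} constructed solitary waves that move apart on a half-line of time. To our knowledge, no exact solution describing an oblique interaction of solitary waves has been constructed.

\subsection{Previous work on internal waves}
Oblique interactions of internal solitary waves have been measured in the ocean \cite{WP}. Small plane solitary solutions of \eqref{eq1}--\eqref{eq3} are constructed in \cite{N1}, and their stability is studied by Chen and Walsh \cite{CW}. Our starting point is the paper of Nilsson \cite{N2}, who obtained the first three-dimensional solutions: doubly periodic waves, and oblique waves with a bright or dark solitary profile. Seth \cite{Seth} added vorticity in the doubly periodic case. In \cite{N2}, periodicity in one direction makes the spectrum discrete and permits a center-manifold reduction. A pattern of finitely many crossing solitary waves has no such direction.

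\subsection{Outline of paper}
Put $\alpha_0=\rho+1/h$ and $\beta_0=(\rho+h)/3$. We start from a plane solitary wave $\eta_*(x)$ that is subcritical, nondegenerate and asymptotic to a multiple of $e^{-\lambda|x|}$ (Definition \ref{adm}). We show that such waves exist in the following two cases.
\begin{itemize}
\item[(a)] $\beta>\beta_0$, $\rho\neq h^{-2}$, and $\alpha-\alpha_0>0$ is sufficiently small.
\item[(b)] $\alpha>\alpha_0$ is arbitrary and $\beta$ is sufficiently large.
\end{itemize}
In case (b) the amplitude is of order one, and for large $\alpha$ the wave nearly touches the bottom or the lid. Let $q=(q_1,\dots,q_N)$ be any solution of the Toda lattice
\begin{equation}\label{toda}
q_j''=e^{-\lambda(q_j-q_{j-1})}-e^{-\lambda(q_{j+1}-q_j)},\qquad q_0=-\infty,\quad q_{N+1}=+\infty.
\end{equation}
Our main result, Theorem \ref{main}, gives for every small $\eps>0$ a solution of \eqref{eq1}--\eqref{eq3} with
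\[
\eta(x,z)=\sum_{j=1}^N\eta_*(x-f_j(z))+o(\eps),\qquad f_j'(z)=\eps q_j'(\eps z)+o(\eps),
\]
uniformly on $\R^2$. The error in $\eta$ decays away from the crests $x=f_j(z)$. Theorem \ref{arms} shows that, in cases (a) and (b), each of the $2N$ arms converges to a single oblique travelling wave.

By a theorem of Moser \cite{Moser}, the limits $v_j^\pm=q_j'(\pm\infty)$ exist and satisfy
\begin{equation}\label{moser}
v_1^+<\dots<v_N^+,\qquad v_j^-=v^+_{N+1-j},
\end{equation}
and every strictly increasing $N$-tuple occurs. From a distance the wave therefore looks like $N$ crossing lines, whose slopes $\eps v_j^++o(\eps)$ may be chosen freely to leading order. Near the crossing the crests approach each other, exchange directions and separate.

The idea that nearly parallel ridges are governed by the Toda lattice is due to del Pino, Kowalczyk, Pacard and Wei \cite{DKPW}, who constructed such solutions of $\Delta u-u+u^p=0$. Their equation has an exponentially decaying Green function. In our problem a bent crest acts as a line source for the potential flow, whose influence decays only algebraically. In addition, every crest carries undamped oscillations. We therefore do not try to show that the errors in the reduced equations are integrable in $z$. We solve a truncated problem on the whole plane, and then show that the truncation is never active. This works because the flux of momentum between two crests is quadratic in the slowly decaying field, and because the Hamiltonian is positive on the oscillatory modes. Localized conservation laws play a similar role in the stability theory of multi-solitons \cite{MMT}.

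Section \ref{sec:form} contains the variational formulation, and section \ref{sec:change} treats the linearization at the flat interface in coordinates that follow a crest. Plane solitary waves and their spectrum are studied in section \ref{sec:spec}. The reduction is carried out in section \ref{sec:red}, and the two theorems are proved in sections \ref{sec:int} and \ref{sec:arms}.

\section{Variational formulation of the travelling wave problem}\label{sec:form}
Let $I_1=(0,1)$, $I_2=(-h,0)$, $\ell_1(Y)=1-Y$, $\ell_2(Y)=1+Y/h$, $\varrho_1=\rho$ and $\varrho_2=1$. We flatten the layers by setting
\[
\varphi_i(x,Y,z)=\phi_i(x,Y+\ell_i(Y)\eta,z),\quad Y\in I_i,\qquad J_i=1+\ell_i'\eta.
\]
For $U=(\eta,\varphi_1,\varphi_2)$ we regard
\[
w=\D U:=(\eta,\eta_x,\eta_z,\nabla\varphi_1,\nabla\varphi_2)
\]
as a function of $(x,z)$ with values in the Hilbert space $E=\R^3\times L^2(I_1)^3\times L^2(I_2)^3$. A field of this form, with $U$ locally in $H^1$, is called a \emph{gradient}. By Poincar\'e's inequality, $L^2_{\rm loc}$ limits of gradients are gradients. We write $\D^*F=0$ if $\iint\ang{F,\D W}\dd x\dd z=0$ for all $W\in H^1$ with bounded support.

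For $W\in\R\times L^2(I_1)\times L^2(I_2)$, let $\iota_zW\in E$ have $W$ in the places occupied by $U_z$ and zero elsewhere. Define $\iota_xW$ likewise. Each $w\in E$ splits orthogonally as $w^\parallel+w^z$, with $w^z$ in the range of $\iota_z$.

Up to a divergence, Luke's Lagrangian \cite{Luke} is
\begin{gather*}
\LL(w)=\frac\alpha2\eta^2+\beta\Big(\sqrt{1+\eta_x^2+\eta_z^2}-1\Big)
+\sum_i\varrho_i\int_{I_i}\Big(\frac{J_i}2|\mathbf u_i|^2+\ell_i\eta_x\varphi_{iY}-\ell_i'\eta\varphi_{ix}\Big)\dd Y,\\
\mathbf u_i=\Big(\varphi_{ix}-\frac{\ell_i\eta_x}{J_i}\varphi_{iY},\ \frac{\varphi_{iY}}{J_i},\ \varphi_{iz}-\frac{\ell_i\eta_z}{J_i}\varphi_{iY}\Big).
\end{gather*}
Since $\LL$ is quadratic in $\nabla\varphi_i$, it is smooth on the subset $-h<\eta<1$ of $E$. It satisfies $\LL(0)=0$ and $\LL'(0)=0$, and it is even in $w^z$. We have to find gradients $w$ with
\begin{equation}\label{EL}
\D^*\LL'(w)=0.
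\end{equation}
Our solutions lie in $H^2_{\rm loc}(\R^2;E)$, so $\eta\in C^{1,1/2}$. Schauder estimates, applied in turn to the Neumann problems for $\phi_i$ and to the mean curvature equation \eqref{eq3}, show that they are smooth solutions of \eqref{eq1}--\eqref{eq3}.

Testing \eqref{EL} with a cut-off function times $U_x$ or $U_z$ gives the conservation laws
\begin{equation}\label{cons}
\partial_xT_{ax}+\partial_zT_{az}=0,\qquad T_{ab}(w)=\ang{\LL'(w),\iota_bU_a}-\delta_{ab}\LL(w),\qquad a,b\in\{x,z\}.
\end{equation}
The $T_{ab}$ are smooth functions of $w$ and are $O(|w|^2)$. With $z$ as time, $\int T_{zz}\dd x$ is the Hamiltonian and $-\int T_{xz}\dd x$ is the momentum.

Let $\ang x=(1+x^2)^{1/2}$. We use the spaces $X_\gamma$ and $\HH$ with norms
\[
\norm F_\gamma=\sup_{x,z}\ \ang x^\gamma\norm F_{H^2((x,x+1)\times(z,z+1);E)},\qquad
\norm\theta=\sup_z\norm\theta_{H^2(z,z+1)}.
\]
Since $H^2$ is an algebra, the weights add in multilinear expressions. We write $(F,G)=\int_\R\ang{F,G}\dd x$, which is in general a function of $z$.

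\section{A change of variables}\label{sec:change}
From now on the speed is \emph{subcritical}, that is,
\begin{equation}\label{sub}
\alpha+\beta k^2>k(\rho\coth k+\coth hk)\qquad\text{for all }k\ge0.
\end{equation}
This holds if $\alpha>\alpha_0$ and $\beta\ge\beta_0$. Let $A_0=\LL''(0)$, and let $\D(\xi)$ be the symbol of $\D$ at $\xi\in\R^2\setminus\{0\}$. Completing the square in the potentials gives
\[
\ang{A_0\D(\xi)U,\D(\xi)U}=\Big(\alpha+\beta|\xi|^2-\frac{\xi_1^2}{|\xi|}(\rho\coth|\xi|+\coth h|\xi|)\Big)|\eta|^2+\sum_i\varrho_i\norm{\nabla(\varphi_i-\varphi_i^\eta)}_{L^2(I_i)}^2.
\]
Here $\varphi_i^\eta$ is the potential of the linearized flow, and $\norm{\nabla\varphi_i^\eta}_{L^2}^2\le C(1+|\xi|)|\eta|^2$. By \eqref{sub} the form is at least $C^{-1}|\D(\xi)U|^2$. Hence
\[
K(\xi)=\D(\xi)\big(\D(\xi)^*A_0\D(\xi)\big)^{-1}\D(\xi)^*
\]
is uniformly bounded on $E$. The symbol $\D(\xi)$ is affine and $|\partial_\xi\D(\xi)U|\le C|\xi|^{-1}|\D(\xi)U|$, so $|\partial_\xi^lK(\xi)|\le C_l|\xi|^{-l}$. The Fourier multiplier $K$ is therefore bounded on $H^2(\R^2;E)$, and a dyadic decomposition shows that its kernel satisfies
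\begin{equation}\label{kernel}
|\nabla^l\check K(x,z)|\le C_l|(x,z)|^{-2-l},\qquad (x,z)\neq0.
\end{equation}

For small $\theta,\tau\in\HH$ choose $f$ and $Z$ with $Z'=1+\tau$ and $f'=\theta Z'$, and put
\[
(SF)(x,s)=F(x+f(s),Z(s)),\qquad K_{\theta,\tau}=SKS^{-1}.
\]
The operator $K_{\theta,\tau}$ does not depend on the constants of integration. Until section \ref{sec:arms} we only use $Z(s)=s$. Then $S$ straightens the curve $x=f(z)$, and we write $K_\theta=K_{\theta,0}$.

\begin{lemma}\label{flat}
\
\begin{itemize}
\item[(i)] $K$ is bounded from $X_{5/4}$ to $X_{3/4}$, and $KF$ is the only gradient $w\in X_{3/4}$ with $\D^*(A_0w-F)=0$.
\item[(ii)] As an operator from $X_{5/4}$ to $X_{3/4}$, $K_{\theta,\tau}$ depends smoothly on $(\theta,\tau)$ near $0\in\HH^2$.
\item[(iii)] Let $\Theta=\Theta^z$ be independent of $z$ and decay exponentially with its derivatives. If $p,p'\in\HH$, then $\norm{K(p\Theta)}_{3/4}\le C\norm p^{3/4}\norm{p'}^{1/4}$.
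\end{itemize}
\end{lemma}

\begin{proof}
(i) Decompose $F$ by a partition of unity at unit scale. For nearby pieces use the $H^2$ bound. For distant pieces use \eqref{kernel} and
\[
\sum_{(x',z')\in\mathbb Z^2}\frac{\ang{x'}^{-5/4}}{1+|x-x'|^2+|z-z'|^2}\le C\sum_{x'}\frac{\ang{x'}^{-5/4}}{\ang{x-x'}}\le\frac C{\ang x}.
\]
The sum defining $KF$ thus converges locally, so $KF$ is a gradient and solves the equation. The difference of two solutions has Fourier transform supported at $\xi=0$. It is a polynomial that decays in $x$, and hence it vanishes.

(ii) We have $S\D S^{-1}=B\D$, where $B$ replaces the entry $U_s$ by $(1+\tau)^{-1}U_s-\theta U_x$. Changing variables in the weak formulation gives
\[
K_{\theta,\tau}=B\big(1+K[(1+\tau)B^*A_0B-A_0]\big)^{-1}K(1+\tau)B^*.
\]
This is smooth in $(\theta,\tau)$ as an operator on $H^2$, which deals with the nearby pieces. Away from the diagonal the kernel is
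\[
\check K\big(x-x'+f(s)-f(s'),\,Z(s)-Z(s')\big)Z'(s').
\]
Each derivative with respect to $(\theta,\tau)$ that falls on $\check K$ comes with a factor $O(|s-s'|)$. By \eqref{kernel} the inverse square bound is preserved, and we sum as before.

(iii) Since $\D^*\Theta=0$, part (i) gives $K\Theta=0$. To estimate $K(p\Theta)$ near $(x,z)$ we may therefore replace $p$ by $p-p(z)$. The local $H^2$ norm of this function at $z'$ is at most $C\norm p^{3/4}\norm{p'}^{1/4}\ang{z-z'}^{1/4}$. The sum over $z'$ now yields $\ang{x-x'}^{-3/4}$ in place of $\ang{x-x'}^{-1}$.
\end{proof}

\section{Plane solitary waves and their spectrum}\label{sec:spec}
The problem linearized at zero has a solution with $\eta=e^{\pm\lambda x}$ when
\[
\Lambda(\lambda):=\alpha-\beta\lambda^2-\lambda(\rho\cot\lambda+\cot h\lambda)=0.
\]
Let $\GG_1$ be the space of gradients $\D W\in L^2(\R;E)$ with $W$ independent of $z$.

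\begin{definition}\label{adm}
Assume \eqref{sub}. A smooth solution $w_*=\D U_*(x)$ of \eqref{EL} with even profile $\eta_*$ is an \emph{admissible solitary wave} if it has the following two properties.
\begin{itemize}
\item[H1.] There are $C_*\ne0$ and $0<\lambda<\pi/\max(1,h)$, with $\Lambda(\lambda)=0>\Lambda'(\lambda)$, such that $w_*$ and its derivatives are $O(e^{-\lambda|x|})$. As $x\to\pm\infty$, $w_*$ differs by $o(e^{-\lambda|x|})$ from the exponential linear solution with $\eta=C_*e^{\mp\lambda x}$.
\item[H2.] With $A_*=\LL''(w_*)$, the form $Q(w)=(A_*w,w)$ is coercive on a subspace of finite codimension in $\GG_1$, and its kernel is spanned by $w_*'$.
\end{itemize}
The Morse index $n$ of $Q$ is called the \emph{index} of the wave.
\end{definition}

In case (a) the existence of the waves below is known \cite{AK,N1}, and their spectrum is analyzed in \cite{CW}. We give a proof that covers both cases and includes H1.

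\begin{proposition}\label{plane}
In cases (a) and (b) there is an admissible solitary wave of index one. In case (b), for each root $\bar\eta$ of $\rho/(1-\bar\eta)+1/(h+\bar\eta)=\alpha$ in $(-h,1)$, there is such a wave with $\eta_*(0)\to\bar\eta$ as $\beta\to\infty$.
\end{proposition}

\begin{proof}
For given $\eta(x)$, minimize $\int\LL\dd x$ over the potentials. Layer $i$ contributes $-\varrho_i/2$ times the Dirichlet integral of the stream function, which equals $\eta$ on the interface and $0$ on the wall. Write the stream function in flattened coordinates as $\ell_i\eta+\upsilon$ with $\upsilon\in H_0^1$. The resulting functional is
\[
\mathcal J(\eta)=\int\Big(\Pi(\eta)+\beta\big(\sqrt{1+\eta_x^2}-1\big)\Big)\dd x-\mathcal R(\eta),\qquad
\Pi(\eta)=\frac{\eta^2}2\Big(\alpha-\frac\rho{1-\eta}-\frac1{h+\eta}\Big),
\]
where
\[
\mathcal R(\eta)=\sum_i\frac{\varrho_i}2\min_{\upsilon}\iint J_i^{-1}\Big(\upsilon_Y^2+\big(J_i\upsilon_x+\ell_i\eta_x(1-\upsilon_Y)\big)^2\Big)\dd Y\dd x.
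\]

Put $X=\mu x$ and $\upsilon=\mu\tilde\upsilon$, with $\mu$ small, and let $H^l_b$ be the Sobolev space in $X$ with weight $\cosh bX$. The integrand of $\mathcal R$ becomes
\[
\mu^2J_i^{-1}\Big(\tilde\upsilon_Y^2+\big(J_i\mu\tilde\upsilon_X+\ell_i\eta_X(1-\mu\tilde\upsilon_Y)\big)^2\Big).
\]
After division by $\mu^2$ the minimization is uniformly coercive in $(\tilde\upsilon_Y,\mu\tilde\upsilon_X)$. For fixed $b\geq 0$ the weight is a perturbation of size $O(\mu)$, by Poincar\'e's inequality. So is the coefficient $\mu\eta_X$, because $H^1$ is an algebra. Hence the minimizing pair lies in $H_b^1(\R;L^2(I_i))$ and depends smoothly on $\eta\in H_b^2$. The bounds are uniform in $\mu$ when $\eta$ is bounded in $H^2_b$ and stays away from the walls. It follows that $\mu^{-2}\mathcal R'$ is uniformly smooth from $H_b^2$ to $L_b^2$, and that its nonlinear part takes values in $L^2_{2b}$. Its linear part has the symbol $\xi^2b_0(\mu\xi)$, where
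\[
b_0(k)=k^{-2}\big(k(\rho\coth k+\coth hk)-\alpha_0\big)\in(0,\beta_0],\qquad b_0(0)=\beta_0.
\]

In case (a) take $\mu^2=\alpha-\alpha_0$ and $\eta=\mu^2u(X)$. In case (b) take $\mu^2=1/\beta$ and $\eta=u(X)$. The equation $\mathcal J'(\eta)=0$ becomes
\begin{equation}\label{long}
P_\mu(-\ii\partial_X)u+F_0(u)+\mu^2F_\mu(u)=0,
\end{equation}
where $F_\mu:H_b^2\to L^2_{2b}$ is uniformly smooth and
\begin{alignat*}{3}
&\text{(a)}\quad&P_\mu&=1+\xi^2(\beta-b_0(\mu\xi)),&F_0(u)&=\tfrac32(h^{-2}-\rho)u^2,\\
&\text{(b)}&P_\mu&=\alpha-\alpha_0+\xi^2(1-\mu^2b_0(\mu\xi)),\qquad&F_0(u)&=\Pi'(u)-(\alpha-\alpha_0)u.
\end{alignat*}
In both cases $P_\mu$ converges locally uniformly to a positive multiple $P_0$ of $\lambda_0^2+\xi^2$, for some $\lambda_0>0$. Since $b_0$ is bounded and analytic in a strip, $|P_\mu|\ge C^{-1}|\xi|^2$ for large $|\xi|$ with $|\operatorname{Im}\xi|\le2\lambda_0$. Thus $1/P_\mu\to1/P_0$ uniformly on the horizontal lines in this strip that avoid $\pm\ii\lambda_0$.

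For $\mu=0$, \eqref{long} is a second order differential equation with an even homoclinic solution $u_0$ of one sign. In case (b) this is because $\Pi>0$ between $0$ and its simple zero $\bar\eta$. By Sturm's theorem the linearization at $u_0$ has one negative eigenvalue and kernel $\R u_0'$. Apply $P_\mu^{-1}$ to \eqref{long} and work with even functions in $H_b^2$, where $b=3\lambda_0/4$. The implicit function theorem gives solutions $u_\mu\to u_0$.

The linearizations of \eqref{long} at $u_\mu$ are self-adjoint with domain $H^2$ and uniformly bounded below, and they converge in the norm resolvent sense. Below a fixed positive number, their spectrum therefore consists of a simple negative eigenvalue and a simple eigenvalue near zero. The latter is zero, with eigenfunction $u_\mu'$. The form $Q$ is the sum of $\mathcal J''(\eta_*)$ and the Dirichlet integrals of the deviations of the potentials from their minimizing values. This proves H2 with $n=1$.

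Finally, $F_0(u_\mu)+\mu^2F_\mu(u_\mu)\to F_0(u_0)$ in $L^2_{2b}$. In the Fourier integral for $u_\mu$ we may thus move the contour to $\operatorname{Im}\xi=\pm5\lambda_0/4$. We cross one simple zero of $P_\mu$, which is purely imaginary by symmetry. It corresponds to the first positive zero $\lambda$ of $\Lambda$, so $\Lambda'(\lambda)<0$. The residue converges to the coefficient of $e^{-\lambda_0|X|}$ in $u_0$, which is not zero. This is H1 for $\eta_*$, with an exponentially smaller remainder. Since $\lambda=O(\mu)$, the weighted estimate for the Dirichlet problem gives the same expansion for the stream functions. Local elliptic estimates bound the derivatives.
\end{proof}

From now on $w_*$ is any admissible solitary wave. Because $\LL$ is even in $w^z$, we have $\LL'(w_*)^z=0$, and $A_*$ respects the splitting $w^\parallel+w^z$. It is uniformly positive on the second part, since for $W=(\eta,\varphi_1,\varphi_2)$
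\[
\ang{A_*\iota_zW,\iota_zW}=\frac{\beta\eta^2}{\sqrt{1+\eta_*'^2}}+\sum_i\varrho_i\int_{I_i}J_{*i}\Big(\varphi_i-\frac{\ell_i\varphi_{*iY}}{J_{*i}}\eta\Big)^2\dd Y.
\]
Put $\Psi_0=U_*'$, $\omega_0=0$ and
\begin{equation}\label{constants}
m=(A_*\iota_z\Psi_0,\iota_z\Psi_0)>0,\qquad \nu=-C_*^2\lambda\Lambda'(\lambda)>0.
\end{equation}

By H2, $Q$ becomes coercive when finitely many squares $(w,F)^2$ are added. By approximation, the $F$ may be taken smooth and compactly supported in the open layers. Then $Q(\D W)\ge C^{-1}\norm{\D W}_{L^2}^2-C\norm W_{L^2}^2$. So $Q(\D W)$, with domain $H^1$, defines a self-adjoint operator on $L^2$ for the inner product $(A_*\iota_z\cdot,\iota_z\cdot)$. Cutting off the potentials shows that $\D H^1$ is dense in $\GG_1$. The operator therefore has exactly $n$ negative eigenvalues $-\omega_1^2,\dots,-\omega_n^2$, with orthonormal eigenfunctions $\Psi_1,\dots,\Psi_n$.

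For $W$ supported near infinity, $Q(\D W)+\omega_k^2(A_*\iota_zW,\iota_zW)$ is coercive in $H^1$ when $k\geq1$. The usual weighted energy estimate and difference quotients then show that
\[
e_k=\D\Psi_k,\qquad\tilde e_k=\iota_z\Psi_k
\]
decay exponentially, together with all $x$-derivatives. For $k=0$ this is part of H1. For every $z$-independent $W$ with bounded $\D W$ we have
\begin{equation}\label{eig}
(A_*e_k,\D W)=-\omega_k^2(A_*\tilde e_k,\iota_zW),\qquad 0\le k\le n.
\end{equation}

The $\eta$-components of $\Psi_0,\dots,\Psi_n$ are linearly independent. Indeed, $Q(\D W)\le0$ on the span of the $\Psi_k$, whereas $Q(\D W)>0$ if $W\in H^1\setminus\{0\}$ has $\eta$-component zero. Choose $\psi\in C_c^\infty(\R)$ with $\int\psi\eta_*'\dd x=1$, orthogonal to the other $n$ components. Let $e_0^*$ and $e^\sharp$ have $\psi$ in the place of $\eta$ and of $\eta_z$ respectively, and zero elsewhere. Put
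\[
\tilde e_0^*=m^{-1}A_*\tilde e_0,\qquad e_k^*=-\omega_k^{-2}A_*e_k,\qquad\tilde e_k^*=A_*\tilde e_k\qquad(1\le k\le n).
\]
The family $(e_k^*,\tilde e_k^*)$ is biorthogonal to $(e_k,\tilde e_k)$. Since $e_1,\dots,e_n$ span a maximal negative subspace, $Q$ is positive, and hence by H2 coercive, on
\begin{equation}\label{coerc}
\{w\in\GG_1:\ (w,e_k^*)=0\text{ for }0\le k\le n\}.
\end{equation}

\section{Reduction near a single crest}\label{sec:red}
We first modify $A_*$ so as to remove the neutral and oscillatory modes. Let $F\otimes F$ denote the operator $w\mapsto(w,F)F$, acting at each fixed $z$, and set
\[
\tilde A=A_*-m\,\tilde e_0^*\otimes\tilde e_0^*+e_0^*\otimes e_0^*+e^\sharp\otimes e^\sharp+2\sum_{k=1}^n\omega_k^2\,e_k^*\otimes e_k^*.
\]
The operators $V=A_*-A_0$ and $\tilde V=\tilde A-A_0$ are exponentially localized in $x$.

\begin{lemma}\label{inv}
The operator $1+K\tilde V$ is invertible on $X_{3/4}$.
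\end{lemma}

\begin{proof}
If $w=\sum t_ke_k+w^\circ$ with $w^\circ$ in the space \eqref{coerc}, then $(\tilde Aw,w)=t_0^2+\sum\omega_k^2t_k^2+Q(w^\circ)$. If $w=w^z$, then $(\tilde Aw,w)$ is the sum of $(w,e^\sharp)^2$ and the squared $A_*$-distance from $w$ to $\R\tilde e_0$. Since $(\tilde e_0,e^\sharp)=1$, both forms are coercive. Integrating in $z$, we see that $\tilde A$ is coercive on the gradients in $L^2(\R^2;E)$.

Let $\tilde K$ be the corresponding Lax--Milgram solution operator. It is bounded on $H^2$, by difference quotients, and $1-\tilde K\tilde V$ is the inverse of $1+K\tilde V$ on $H^2$. Write $\tilde V=\gamma V_1\gamma$, where $\gamma(x)=\operatorname{sech}\delta_0x$ and $\delta_0$ is so small that $V_1$ is bounded on $H^2$. Then $1+\mathcal T$, with $\mathcal T=\gamma K\gamma V_1$, is also invertible on $H^2$.

Decompose $\mathcal T$ by a partition of unity in $z$ at unit scale. By \eqref{kernel} the block $(l,l')$ has norm at most $C\ang{l-l'}^{-2}$. Conjugation by $\varpi(z)=\ang{\delta(z-z_0)}^{-3/4}$ changes this block by at most $C\delta^{3/4}\ang{l-l'}^{-5/4}$. By Schur's test, $\norm{\varpi\mathcal T\varpi^{-1}-\mathcal T}\le C\delta^{3/4}$. For a fixed small $\delta$, the operator $1+\mathcal T$ is thus invertible in the norm $\norm{\varpi F}_{H^2}$, uniformly in $z_0$.

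Since $\varpi\in L^2(\R)$, the supremum of these norms over $z_0$ is equivalent to $\sup_z\norm F_{H^2(\R\times(z,z+1))}$. Multiplication by $\gamma$ maps $X_{3/4}$ into the space with this norm, and $\gamma V_1$ maps that space into $X_{5/4}$. The required inverse is $1-K\gamma V_1(1+\mathcal T)^{-1}\gamma$.
\end{proof}

For $g\in X_{5/4}$ write $g_k=(g,e_k)$ and $\tilde g_k=(g,\tilde e_k)$. The reduced system for $c=(p,a_1,b_1,\dots,a_n,b_n)$ will be
\begin{equation}\label{ode}
mp'=-g_0,\qquad a_k'=b_k-\tilde g_k,\qquad b_k'=-\omega_k^2a_k+g_k\qquad(1\le k\le n).
\end{equation}
For arbitrary small $(c,g)\in\HH^{2n+1}\times X_{5/4}$, not necessarily satisfying \eqref{ode}, define in turn
\begin{equation}\label{defs}
\begin{aligned}
G&=g-(\tilde g_0+mp)\tilde e_0^*-\textstyle\sum_{k\ge1}(g_ke_k^*+\tilde g_k\tilde e_k^*),\\
r^\circ&=-(1+K\tilde V)^{-1}KG,\\
\theta&=p+\tilde g_0/m+(r^\circ,\tilde e_0^*),\\
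r&=r^\circ+\textstyle\sum_{k\ge1}\big(a_ke_k+(b_k-\tilde g_k)\tilde e_k\big),\\
\sigma&=Vr-m\theta\tilde e_0^*+g,\\
v&=r+(K-K_\theta)\sigma-\theta\tilde e_0,\\
\MM(c,g)&=\LL'(w_*+v)-\LL'(w_*)-A_*v+V(K-K_\theta)\sigma.
\end{aligned}
\end{equation}
Here $\theta$ is the slope of the crest and $v$ is the deviation from the plane wave. By Lemmas \ref{flat} and \ref{inv}, $\theta\in\HH$, $v\in X_{3/4}$ and $\MM\in X_{5/4}$ depend smoothly on $(c,g)$, and
\begin{equation}\label{basic}
\norm\theta+\norm v_{3/4}\le C(\norm c+\norm g_{5/4}),\qquad\norm{\MM}_{5/4}\le C(\norm c+\norm g_{5/4})^2.
\end{equation}

\begin{proposition}\label{red}
Suppose that $(c,g)$ is small and satisfies \eqref{ode}. Let $f'=\theta$ and $SF(x,z)=F(x+f(z),z)$. Then $w=S^{-1}(w_*+v)$ is a gradient, and
\begin{equation}\label{defect}
\D^*\LL'(w)=\D^*S^{-1}(\MM(c,g)-g).
\end{equation}
Moreover,
\begin{equation}\label{slave}
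\Big\lVert v+p\tilde e_0-\sum_{k\ge1}(a_ke_k+b_k\tilde e_k)\Big\rVert_{3/4}+\norm{\theta-p}\le C\big(\norm g_{5/4}+\norm c^{3/4}\norm g_{5/4}^{1/4}+\norm c^2\big).
\end{equation}
\end{proposition}

\begin{proof}
Since $r^\circ=-K(\tilde Vr^\circ+G)$, the field $r^\circ$ is a gradient and $\D^*(\tilde Ar^\circ+G)=0$. Let $t_k=(r^\circ,e_k^*)$. Then $t_0'=(r^\circ,e^\sharp)$, and $t_k'=(r^\circ,\tilde e_k^*)$ for $k\geq1$ by \eqref{eig}. Test the equation with $u(z)\Psi_k$, whose gradient is $ue_k+u'\tilde e_k$. Using \eqref{eig} and biorthogonality, we get
\[
t_0-t_0''=-g_0-mp'=0,\qquad\omega_k^2t_k-t_k''=0\quad(k\ge1).
\]
The $t_k$ are bounded, so they vanish. Therefore $\tilde Ar^\circ=A_*r^\circ-m(r^\circ,\tilde e_0^*)\tilde e_0^*$, and
\[
\D^*\Big(A_*r^\circ-m\theta\tilde e_0^*+g-\sum_{k\ge1}(g_ke_k^*+\tilde g_k\tilde e_k^*)\Big)=0.
\]
For $k\ge1$, \eqref{ode} gives $a_ke_k+(b_k-\tilde g_k)\tilde e_k=\D(a_k\Psi_k)$ and
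\[
A_*\D(a_k\Psi_k)+g_ke_k^*+\tilde g_k\tilde e_k^*=b_k'e_k^*+b_k\tilde e_k^*.
\]
The right-hand side is annihilated by $\D^*$, by \eqref{eig}. Adding these identities shows that $r$ is a gradient with $\D^*(A_0r+\sigma)=0$. By Lemma \ref{flat}(i), $r=-K\sigma$. Hence $v=-K_\theta\sigma-\theta\tilde e_0$ and
\[
w=\D\big[U_*(x-f(z))\big]-KS^{-1}\sigma,
\]
which is a gradient. The definitions \eqref{defs} now give
\[
\LL'(w_*+v)=\LL'(w_*)+(\sigma-A_0K_\theta\sigma)+\MM-g.
\]
The first term on the right is annihilated by $\D^*S^{-1}$, because $\LL'(w_*)^z=0$ and $w_*$ solves the plane problem for each fixed $z$. So is the second, by the definition of $K$. This proves \eqref{defect}. The estimate \eqref{slave} follows from Lemma \ref{flat}(ii), (iii), since $\norm{p'}\le C\norm g_{5/4}$.
\end{proof}

\section{Oblique interactions}\label{sec:int}
Fix $N\ge2$ and a solution $q$ of \eqref{toda}. Its first three derivatives are bounded. By \eqref{moser} there is a $\kappa>0$ such that $q_{j+1}(t)-q_j(t)\ge7\kappa|t|-C$. For small $\eps>0$ define $L$ by
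\begin{equation}\label{Ldef}
m\eps^2=\nu e^{-\lambda L}.
\end{equation}
In this section constants do not depend on $\eps$, and $o(\cdot)$ refers to $\eps\to0$, uniformly in $z$.

\subsection{A truncated problem}
Let $\mathcal B$ be the set of $(g^1,\dots,g^N)$ with $\norm{g^j}_{5/4}\le\eps L^{-1/2}$. We shall define a map of $\mathcal B$ into itself. For functions $c^j=(p^j,a^j_k,b^j_k)$ put
\[
\mathcal D(z)^2=\sum_j\Big(\big(p^j-\eps q_j'(\eps z)\big)^2+\sum_{k\ge1}\big(\omega_k^2(a_k^j)^2+(b_k^j)^2\big)\Big),\qquad
\vartheta=\vartheta_0\Big(\frac{\mathcal D^2}{\kappa^2\eps^2}\Big),
\]
where $\vartheta_0$ is smooth, equal to $1$ on $[0,1]$ and equal to $0$ on $[4,\infty)$. Let
\[
\hat g^j=g^j-(1-\vartheta)\Big[\big(g_0^j+m\eps^2q_j''(\eps z)\big)e_0^*+\sum_{k\ge1}\big(g_k^je_k^*+\tilde g_k^j\tilde e_k^*\big)\Big].
\]
Given an element of $\mathcal B$, we solve the ordinary differential equations \eqref{ode} for all pairs $(c^j,\hat g^j)$ together, with $\mathcal D(0)=0$. The derivative of $\mathcal D^2$ is $\vartheta$ times a term of size $O(\mathcal D\eps L^{-1/2})$. So the solution is global and $\mathcal D\le2\kappa\eps$. The equations then give $\norm\vartheta\le C$, $\norm{c^j}\le C\eps$ and $\norm{\hat g^j}_{5/4}\le C\eps L^{-1/2}$.

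Apply Proposition \ref{red} to $(c^j,\hat g^j)$, with $f_j(0)=jL+q_j(0)$. We obtain crests $f_j$ and gradients $w^j=S_j^{-1}(w_*+v^j)$, and \eqref{slave} reads
\begin{equation}\label{modes}
v^j=-p^j\tilde e_0+\sum_{k\ge1}(a_k^je_k+b_k^j\tilde e_k)+o(\eps)\ \text{ in }X_{3/4},\qquad f_j'=p^j+o(\eps).
\end{equation}
In particular $|f_j'-\eps q_j'(\eps z)|\le3\kappa\eps$, so the gaps $d_j=f_{j+1}-f_j$ satisfy
\begin{equation}\label{gap}
d_j(z)\ge L-C+\kappa\eps|z|.
\end{equation}

Let $x_j=(f_j+f_{j+1})/2$, $x_0=-\infty$ and $x_N=+\infty$. Let $\chi$ be smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. The functions $\chi_j=\chi(x-x_{j-1})-\chi(x-x_j)$ form a partition of unity. Put
\[
w=\sum_jw^j,\qquad\mathcal I=\LL'(w)-\sum_j\LL'(w^j),\qquad g^j_{\rm new}=\MM(c^j,\hat g^j)+S_j(\chi_j\mathcal I).
\]
By \eqref{defect},
\begin{equation}\label{total}
\D^*\LL'(w)=\D^*\sum_jS_j^{-1}(g^j_{\rm new}-\hat g^j).
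\end{equation}

We check that the new element lies in $\mathcal B$. In local $H^2$ norms, $\mathcal I$ is bounded by $C$ times the sum of the products of $w^i$ and $w^l$ with $i\ne l$, and $w^i$ is bounded by $C(e^{-\lambda|x-f_i|}+\eps\ang{x-f_i}^{-3/4})$. Near the support of $\chi_j$ we have, for $i\neq j$ and $l\neq i$,
\[
|x-f_i|\ge\max(|x-f_j|,L/2)-C,\qquad |x-f_i|+|x-f_l|\ge L-C.
\]
Multiply by $\ang{x-f_j}^{5/4}$. Products of two exponential terms contribute $O(\eps^2L^{5/4})$, mixed products $O(\eps L^{-3/4})$, and products of two algebraic terms $O(\eps^2)$. Together with \eqref{basic} this gives $\norm{g^j_{\rm new}}_{5/4}\le C\eps L^{-3/4}\le\eps L^{-1/2}$.

We give $\mathcal B$ the topology of weak convergence in $H^2_{\rm loc}$, in which it is compact and convex. The map is continuous for this topology. The coefficients $g_k^j,\tilde g_k^j$ of a convergent sequence converge locally uniformly, hence so do the $c^j$. The sums in the proof of Lemma \ref{flat} have uniformly small tails. Thus $K$ and, by uniqueness, $(1+K\tilde V)^{-1}$ preserve local weak convergence of bounded sequences. So does $K_\theta$, because the slopes $\theta$ converge locally uniformly.

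It remains to consider the nonlinear terms, for which we need strong convergence in the variable $Y$ as well. We obtain it by a choice of $\mathcal B$. Let $E_1\subset E$ be defined like $E$, with $H^1(I_i)$ in place of $L^2(I_i)$. It is compactly embedded in $E$. Let $X_\gamma^+$ consist of those $F\in X_\gamma$ for which $\partial_YF$ satisfies the same weighted bound in local $H^1$ norms in $(x,z)$. Since $H^2\cdot H^1\subset H^1$ in two dimensions, and the integrands in $\LL$ are polynomial in $\nabla\varphi_i$, the nonlinear terms obey the same estimates in $X_\gamma^+$ as in $X_\gamma$. The operators $K_\theta$ do so too. Indeed, if $KF=\D U$, then $\partial_Y\varphi_{ix}$ and $\partial_Y\varphi_{iz}$ are horizontal derivatives of $\varphi_{iY}$. The Poisson equation for $\varphi_i$ expresses $\partial_Y\varphi_{iY}$ through $\partial_YF$ and first horizontal derivatives of $F$ and $KF$. This applies also to $r^\circ=-K(\tilde Vr^\circ+G)$ and to $\Psi_k$, where the equation is solved for $\varphi_{iYY}$, whose coefficient is positive. Finally, $(K-K_\theta)\sigma=O(\eps^2)$ in $X^+_{3/4}$, as one sees by subtracting the two Poisson equations in the straightened coordinates. The bound $g^j_{\rm new}=O(\eps L^{-3/4})$ therefore holds in $X^+_{5/4}$ if $\norm{g^j}_{X^+_{5/4}}\le\eps L^{-1/2}$, and we add this condition to the definition of $\mathcal B$. All the fields above are then bounded in $H^2_{\rm loc}(\R^2;E)\cap H^1_{\rm loc}(\R^2;E_1)$. This space embeds compactly in $C_{\rm loc}(\R^2;E)$, by Rellich's theorem and interpolation. Hence the fields converge locally uniformly, and so do the nonlinear terms.

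By the Schauder--Tychonoff theorem there is a fixed point. Let $\mathcal Z$ be the largest open interval around $0$ on which $\mathcal D<\kappa\eps$. For $z\in\mathcal Z$ we have $\hat g^j=g^j=g^j_{\rm new}$. By \eqref{total}, $w$ solves \eqref{EL} in the strip $\R\times\mathcal Z$. We shall prove that
\begin{equation}\label{goal}
\sup_{\mathcal Z}\mathcal D=o(\eps).
\end{equation}
This implies that $\mathcal Z=\R$ for small $\eps$.

\subsection{Momentum}
Write $w=\bar w+v$, where $\bar w=\D\bar U$ for each fixed $z$, with $\bar U=\sum_jU_*(x-f_j)$, and $v=\sum_jS_j^{-1}v^j$. Thus $\bar w=\sum_jw_*(x-f_j)$ and $\bar w^z=0$. For $|x-x_j|\le1$ we have $|v|\le C\eps d_j^{-3/4}$. By H1, $e^{\lambda d_j/2}\bar w$ differs there by $o(1)$ from the linear solution with $\eta=2C_*\cosh\lambda(x-x_j)$.

On $z$-independent linear solutions the quadratic part of $T_{xx}$ is constant in $x$ and equals
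\[
\frac\beta2\eta_x^2-\frac\alpha2\eta^2+\sum_i\frac{\varrho_i}2\int_{I_i}(\varphi_{ix}^2-\varphi_{iY}^2)\dd Y.
\]
For the solution just mentioned, $\varphi_2=2C_*\sinh\lambda(x-x_j)\cos\lambda(Y+h)/\sin\lambda h$, and $\varphi_1$ is analogous. Evaluating at $x=x_j$ and using $\Lambda(\lambda)=0$ gives the value
\[
C_*^2\Big(\lambda(\rho\cot\lambda+\cot h\lambda)+\frac{\rho\lambda^2}{\sin^2\lambda}+\frac{h\lambda^2}{\sin^2h\lambda}-2\alpha\Big)=C_*^2\lambda\Lambda'(\lambda)=-\nu.
\]
Hence
\begin{equation}\label{stress}
T_{xx}(\bar w)=-(\nu+o(1))e^{-\lambda d_j}\qquad\text{for }|x-x_j|\le1.
\end{equation}

Define the momentum and the Hamiltonian of the $j$th crest by
\[
\mathcal P_j=-\int\chi_jT_{xz}(w)\dd x,\qquad\mathcal H_j=\int\chi_jT_{zz}(w)\dd x.
\]
The function $T_{xz}$ is odd in $w^z$. From \eqref{modes} and the orthogonality of the $\Psi_k$ we get $\mathcal P_j=mp^j+o(\eps)$. By \eqref{gap},
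\begin{equation}\label{integrable}
\int_\R e^{-\lambda d_j}\dd z\le C\eps,\qquad\int_\R\eps^2d_j^{-3/2}\dd z\le C\eps L^{-1/2}.
\end{equation}
By \eqref{cons}, $\mathcal P_j'=-\int(\chi_{jx}T_{xx}+\chi_{jz}T_{xz})\dd x$ on $\mathcal Z$. Here $\chi_{jz}=O(\eps)$ and $T(w)-T(\bar w)=O(|\bar w||v|+|v|^2)$. So \eqref{stress}, \eqref{integrable} and the Cauchy--Schwarz inequality give
\[
mf_j'(z)=m\eps q_j'(0)+\nu\int_0^z\big(e^{-\lambda d_{j-1}}-e^{-\lambda d_j}\big)\dd z'+o(\eps),\qquad z\in\mathcal Z,
\]
where $d_0=d_N=\infty$.

By \eqref{Ldef}, the functions $\tilde q_j(t)=f_j(t/\eps)-jL$ thus satisfy the integrated form of \eqref{toda} up to $o(1)$, and $\tilde q(0)=q(0)$. The gaps of both $q$ and $\tilde q$ are at least $\kappa|t|-C$. The supremum $\delta(t)$ of $|\tilde q'-q'|$ over $[0,t]$ therefore satisfies
\[
\delta(t)\le o(1)+C\int_0^tse^{-\lambda\kappa s}\delta(s)\dd s\qquad\text{for }t\geq0,\ t/\eps\in\mathcal Z.
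\]
The same holds for negative $t$. Gronwall's inequality gives $\delta=o(1)$ uniformly. Consequently, on $\mathcal Z$,
\begin{equation}\label{shadow}
p^j=\eps q_j'(\eps z)+o(\eps),\qquad\nu e^{-\lambda d_j}=m\eps^2e^{-\lambda(q_{j+1}-q_j)(\eps z)}+o(\eps^2).
\end{equation}

\subsection{The Hamiltonian}
We first compute $\mathcal E=\int\LL(\bar w)\dd x$ as a function of the numbers $f_1<\dots<f_N$, when $d=\min d_j$ is large. Since each $w_*(x-f_j)$ is a plane solution,
\begin{equation}\label{first}
|(\LL'(\bar w),\D W)|\le C\int\sum_{i\ne l}e^{-\lambda|x-f_i|-\lambda|x-f_l|}\,|\D W|\dd x\qquad\text{for }\D W\in\GG_1.
\end{equation}
We have $\partial\mathcal E/\partial f_j=-(\LL'(\bar w),w_*'(x-f_j))$. The gradient $w_*'(x-f_j)$ differs from $\D(\chi_j\bar U_x)$ by $O(e^{-\lambda d/2})$ in $L^1(\R)$. An integration by parts gives $(\LL'(\bar w),\D(\chi_j\bar U_x))=\int\chi_{jx}T_{xx}(\bar w)\dd x$. So, by \eqref{stress} and \eqref{first},
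\[
\frac{\partial\mathcal E}{\partial f_j}=\nu\big(e^{-\lambda d_{j-1}}-e^{-\lambda d_j}\big)+o(e^{-\lambda d}).
\]
Integrating along the path $f_j+jt$, $t\ge0$, we obtain
\[
\mathcal E=N\int\LL(w_*)\dd x-\frac\nu\lambda\sum_je^{-\lambda d_j}+o(e^{-\lambda d}).
\]

By \eqref{cons}, $\mathcal H=\sum_j\mathcal H_j$ is constant on $\mathcal Z$. Since $\LL$ is even in $w^z$,
\[
T_{zz}=\tfrac12\ang{\LL''(w^\parallel)w^z,w^z}-\LL(w^\parallel)+O(|w^z|^4).
\]
For fixed $z$ we have $v^\parallel\in\GG_1$, and $v=O(\eps)$ in $L^2(\R)\cap L^\infty(\R)$. We expand $\int T_{zz}\dd x$ in $v$. The linear term is $O(\eps^3L^{1/2})$ by \eqref{first}, and the cubic remainder is $O(\eps^3)$. The quadratic terms are found from \eqref{modes} and \eqref{eig}, using that $\ang x^{-3/4}$ is square integrable. The result is
\[
\mathcal H+N\int\LL(w_*)\dd x=\frac m2\sum_j(p^j)^2+\frac\nu\lambda\sum_je^{-\lambda d_j}+\frac12\sum_{j,k}\big(\omega_k^2(a_k^j)^2+(b_k^j)^2\big)+o(\eps^2).
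\]
By \eqref{shadow}, the first two terms on the right equal $m\eps^2$ times the energy of $q$, up to $o(\eps^2)$. That energy is conserved by \eqref{toda}. The third term vanishes at $z=0$, so it is $o(\eps^2)$ on all of $\mathcal Z$. Together with \eqref{shadow} this proves \eqref{goal}.

Thus $w$ solves \eqref{EL} on the whole plane. By \eqref{modes} and \eqref{goal} we have arrived at the following result.

\begin{theorem}\label{main}
Let $\eta_*$ be an admissible solitary wave, for instance one of the waves that exist in cases (a) and (b). Let $N\ge2$, let $q$ be any solution of \eqref{toda}, and define $L$ by \eqref{constants} and \eqref{Ldef}. For all sufficiently small $\eps>0$, problem \eqref{eq1}--\eqref{eq3} has a smooth solution on the whole horizontal plane such that
\[
\Big|\eta(x,z)-\sum_{j=1}^N\eta_*(x-f_j(z))\Big|\le o(\eps)\sum_{j=1}^N\ang{x-f_j(z)}^{-3/4}\qquad\text{for all }(x,z)\in\R^2.
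\]
The crests $f_1<\dots<f_N$ satisfy
\[
f_j(0)=jL+q_j(0),\qquad\sup_{z\in\R}|f_j'(z)-\eps q_j'(\eps z)|=o(\eps).
\]
The bound for $\eta$ also holds for $|\D U-\D\sum_jU_*(x-f_j(z))|$, which includes the velocity fields.
\end{theorem}

\begin{remark}
If $q$ is even, our map commutes with the reflection $z\mapsto-z$, and the fixed point can be taken symmetric. Then $\eta_z=\phi_{iz}=0$ on $z=0$, so this plane may be replaced by a rigid wall. For $N=2$ the half $z>0$ of the solution consists of an incident and a reflected solitary wave, both travelling almost parallel to the wall. There is no third wave. For gravity waves at such angles, Miles's theory \cite{Miles} predicts a Mach stem.
\end{remark}

\section{The arms at infinity}\label{sec:arms}
In this section $n=1$, as in cases (a) and (b), and we write $\omega=\omega_1$, $a=a_1$ and $b=b_1$. A small pair $(c,g)$ that satisfies \eqref{ode} and $g=\MM(c,g)$ will be called a \emph{single-crest solution}. By Proposition \ref{red} it generates a solution $w$ of \eqref{EL}. By \eqref{cons}, $\mathcal P=-\int T_{xz}\dd x$ and $\mathcal H=\int T_{zz}\dd x$ are then constant.

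\begin{lemma}\label{rigid}
Every sufficiently small single-crest solution is constant or periodic in $z$. It is determined by $(\mathcal P,\mathcal H)$ up to a translation in $z$.
\end{lemma}

\begin{proof}
\emph{Step 1: plane waves.} If $p$ is constant, $g$ is independent of $z$ and $g_0=0$, then $c=(p,\omega^{-2}g_1,\tilde g_1)$ solves \eqref{ode}. For each small $p$, the implicit function theorem gives such a $g$ with $g=\MM-\mu e_0^*$, where $\mu=(\MM,e_0)$. The slope $\theta=\theta_0$ is constant and $w$ is a function of $x-\theta_0z$. The quantity $U_z+\theta_0U_x$ has zero gradient and decays, so it vanishes.

By \eqref{defect}, $w$ solves \eqref{EL} with the additional force $\mu\psi(x-f(z))$. Integrating the corresponding momentum balance over $x$ gives $\mu\int\psi(x-f)\eta_x\dd x=0$, so $\mu=0$. We have found constant single-crest solutions with $\mathcal P=mp+O(p^2)$. Thus every small value of $\mathcal P$ occurs.

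At such a wave the functional
\[
\mathcal H-\theta_0\mathcal P=\int\big(\ang{\LL'(w),\iota_z(U_z+\theta_0U_x)}-\LL(w)\big)\dd x
\]
is stationary under all variations with $\delta w^\parallel=\D W\in\GG_1$ and $\delta w^z\in L^2$. Indeed, its first variation is $-(\LL'(w),\D W-\theta_0\iota_zW_x)$, which vanishes by \eqref{EL}.

\emph{Step 2: a scalar equation.} For arbitrary small $c\in\HH^3$, solve $g=\MM(c,g)$ by the implicit function theorem. Then $g=O(\norm c^2)$. Evaluating $\mathcal P$ and $\mathcal H$ at $w_*+v$ gives smooth maps from $\HH^3$ to $\HH$. By \eqref{defs}, $v^\parallel(\cdot,z)\in\GG_1$ for each $z$, even if \eqref{ode} fails, and $\mathcal P=mp+O(\norm c^2)$.

Fix a small constant $\mathcal P_0$, and solve $\mathcal P=\mathcal P_0$ for $p$ in terms of $(a,b)$. Let $(a_0,b_0,\mathcal H_0)$ be the values at the plane wave with momentum $\mathcal P_0$, and put $\zeta=\omega(a-a_0)+\ii(b-b_0)$. A single-crest solution with momentum $\mathcal P_0$ satisfies
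\begin{equation}\label{scalar}
\zeta'=-\ii\omega\zeta+\mathcal F_1(\zeta),\qquad 2(\mathcal H-\mathcal H_0)=|\zeta|^2+\mathcal F_2(\zeta).
\end{equation}
The maps $\mathcal F_l$ are smooth in $(\zeta,\mathcal P_0)$ and commute with translations. By Step 1, $\mathcal F_l$ vanishes to order $l$ at $\zeta=0$. When $\mathcal P_0=0$ it vanishes to order $l+1$, because then $g$ and $p$ are $O(\norm\zeta^2)$ and $v=ae_1+b\tilde e_1+O(\norm\zeta^2)$.

\emph{Step 3: changes of time.} Apart from $K$ and $K_\theta$, all operations used to define $\mathcal F_l$ act at each fixed $z$. Replace these two operators everywhere by $K_{0,\tau}$ and $K_{\theta,\tau}$. By Lemma \ref{flat}(ii) we obtain smooth maps $\mathcal F_l(\zeta;\tau)$ that commute with translations. By the uniqueness in the implicit function theorem,
\[
\mathcal F_l(\zeta\circ Z;Z'-1)=\mathcal F_l(\zeta)\circ Z.
\]
The orders of vanishing in Step 2 therefore hold for every small $\tau$. By Taylor's formula, for small $A>0$ the map
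\begin{equation}\label{scaled}
(u,\tau)\mapsto A^{-l}\mathcal F_l(Au;\tau)
\end{equation}
is $O(A+|\mathcal P_0|)$ in $C^1$, for $u$ in a bounded subset of $\HH$.

\emph{Step 4: periodicity.} Consider a single-crest solution of size at most $\eps_1$. The first equation in \eqref{scalar} bounds $\norm{\zeta'}$ by $C\norm\zeta$, so $\norm\zeta\le C\sup|\zeta|$ by interpolation. By the second equation, either $\zeta=0$ and $\mathcal H=\mathcal H_0$, or
\[
A^2:=2(\mathcal H-\mathcal H_0)>0,\qquad|\zeta|/A=1+O(\eps_1)\quad\text{in }\HH.
\]
In the first case we have the plane wave. In the second case $(\arg\zeta)'=-\omega+O(\eps_1)$ in $\HH$. So there is a change of time $Z$ with
\[
\zeta(Z(s))=Au(s),\qquad u(s)=(1+\varsigma(s))e^{-\ii\omega s},
\]
where $\varsigma$ and $\tau=Z'-1$ are $O(\eps_1)$ in $\HH$. Equations \eqref{scalar} imply
\[
(1+\varsigma)^2=1-A^{-2}\mathcal F_2(Au;\tau),\qquad
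\frac\omega{1+\tau}=\omega-\operatorname{Im}\frac{\mathcal F_1(Au;\tau)}{Au}.
\]
By the bound on \eqref{scaled}, this system has at most one small solution $(\varsigma,\tau)\in\HH^2$ for given $(\mathcal P_0,A)$. The system is invariant under $s\mapsto s+2\pi/\omega$, so the solution is periodic. Hence $\zeta$ is periodic and unique up to translation. The same follows for $p$ and $g$, which are determined by $\zeta$ and $\mathcal P_0$.
\end{proof}

Now let $w$ be the solution of Theorem \ref{main}, with $\eps$ small and fixed. By \eqref{cons} and \eqref{integrable}, the derivatives of $\mathcal P_j$ and $\mathcal H_j$ are integrable over $\R$. So these functions have limits as $z\to\pm\infty$.

Let $t_l\to+\infty$. As in the proof of continuity in section \ref{sec:int}, the translates of $(c^j,g^j)$ by $t_l$ converge locally uniformly along a subsequence. By \eqref{gap}, the translates of $S_j(\chi_j\mathcal I)$ and of $S_jw^i$, $i\ne j$, tend to zero locally uniformly. The limit is therefore a single-crest solution of size $O(\eps)$. On the support of $\chi_j$ we have $|T(w)|\le C\ang{x-f_j}^{-3/2}$. By dominated convergence, the limit has momentum $\mathcal P_j(+\infty)$ and Hamiltonian $\mathcal H_j(+\infty)$.

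By Lemma \ref{rigid}, all such limits are translates of one constant or periodic solution. In particular, the average of $f_j'$ over $[t,t+Z_0]$ converges as $t\to+\infty$, where $Z_0$ is a period of that solution. The same argument applies at $-\infty$, and we obtain our second theorem.

\begin{theorem}\label{arms}
Suppose that $\eta_*$ has index one, as in cases (a) and (b), and let $\eta$ be the solution in Theorem \ref{main}, with $\eps$ sufficiently small. Then the limits
\[
\theta_j^\pm=\lim_{z\to\pm\infty}\frac{f_j(z)}z=\eps v_j^\pm+o(\eps)
\]
exist. For each of the $2N$ arms there is a solution $\eta_j^\pm$ of \eqref{eq1}--\eqref{eq3} that is periodic in the direction $(\theta_j^\pm,1)$ and tends to zero as $|x-\theta_j^\pm z|\to\infty$. There are functions $x_j^\pm(t)$ and $z_j^\pm(t)$ such that
\[
\eta\big(x+f_j(t),\,z+t\big)-\eta_j^\pm\big(x+x_j^\pm(t),\,z+z_j^\pm(t)\big)\longrightarrow0\qquad\text{as }t\to\pm\infty,
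\]
locally uniformly in $(x,z)$.
\end{theorem}

\begin{remark}
The limits $\eta_j^\pm$ are oblique travelling waves in the sense of \cite{GH,N2}. Each is either a plane solitary wave, or one whose crest carries a periodic modulation of amplitude $o(\eps)$, of the kind found in \cite{GHS}. We do not decide whether the modulation can vanish on all arms at once.
\end{remark}

\begin{remark}
Both the smallness of the angles and the subcriticality condition \eqref{sub} are used in an essential way. The theorems say nothing about interactions at large angles. Nor do they apply to pure gravity solitary waves, which are supercritical and can radiate when they meet.
\end{remark}

\begin{thebibliography}{99}
\bibitem{AB} M.~J. Ablowitz and D.~E. Baldwin. Nonlinear shallow ocean-wave soliton interactions on flat beaches. \emph{Phys. Rev. E}, 86:036305, 2012.
\bibitem{AK} C.~J. Amick and K. Kirchg\"assner. A theory of solitary water-waves in the presence of surface tension. \emph{Arch. Ration. Mech. Anal.}, 105:1--49, 1989.
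\bibitem{BGW} B. Buffoni, M.~D. Groves and E. Wahl\'en. A variational reduction and the existence of a fully localised solitary wave for the three-dimensional water-wave problem with weak surface tension. \emph{Arch. Ration. Mech. Anal.}, 228:773--820, 2018.
\bibitem{CW} R.~M. Chen and S. Walsh. Orbital stability of internal waves. arXiv:2102.13590, 2021.
\bibitem{CN} W. Craig and D.~P. Nicholls. Traveling two and three dimensional capillary gravity water waves. \emph{SIAM J. Math. Anal.}, 32:323--359, 2000.
\bibitem{DKPW} M. del Pino, M. Kowalczyk, F. Pacard and J. Wei. The Toda system and multiple-end solutions of autonomous planar elliptic problems. \emph{Adv. Math.}, 224:1462--1516, 2010.
\bibitem{GH} M.~D. Groves and M. Haragus. A bifurcation theory for three-dimensional oblique travelling gravity-capillary water waves. \emph{J. Nonlinear Sci.}, 13:397--447, 2003.
\bibitem{GHS} M.~D. Groves, M. Haragus and S.-M. Sun. A dimension-breaking phenomenon in the theory of steady gravity-capillary water waves. \emph{Phil. Trans. R. Soc. A}, 360:2189--2243, 2002.
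\bibitem{GM} M.~D. Groves and A. Mielke. A spatial dynamics approach to three-dimensional gravity-capillary steady water waves. \emph{Proc. R. Soc. Edinburgh Sect. A}, 131:83--136, 2001.
\bibitem{GS} M.~D. Groves and S.-M. Sun. Fully localised solitary-wave solutions of the three-dimensional gravity-capillary water-wave problem. \emph{Arch. Ration. Mech. Anal.}, 188:1--91, 2008.
\bibitem{Gui} C. Gui, S. Lai, Y. Liu, J. Wei and W. Yang. From KP-I lump solution to travelling wave of 3D gravity capillary water wave problem. arXiv:2509.06084, 2025.
\bibitem{HP} M. Haragus-Courcelle and R.~L. Pego. Spatial wave dynamics of steady oblique wave interactions. \emph{Phys. D}, 145:207--232, 2000.
\bibitem{HTW} B. Hilder, G. To and E. Wahl\'en. Global bifurcation of doubly periodic gravity-capillary waves on Beltrami flows. arXiv:2607.03282, 2026.
\bibitem{K} K. Kirchg\"assner. Wave-solutions of reversible systems and applications. \emph{J. Differential Equations}, 45:113--127, 1982.
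\bibitem{LN} E. Lokharu and D. Nilsson. Nonexistence of fully localized three-dimensional solitary gravity waves. arXiv:2612.05401, 2026.
\bibitem{Luke} J.~C. Luke. A variational principle for a fluid with a free surface. \emph{J. Fluid Mech.}, 27:395--397, 1967.
\bibitem{MMT} Y. Martel, F. Merle and T.-P. Tsai. Stability and asymptotic stability in the energy space of the sum of $N$ solitons for subcritical gKdV equations. \emph{Comm. Math. Phys.}, 231:347--373, 2002.
\bibitem{Miles} J.~W. Miles. Obliquely interacting solitary waves; Resonantly interacting solitary waves. \emph{J. Fluid Mech.}, 79:157--169 and 171--179, 1977.
\bibitem{MRT} M. Ming, F. Rousset and N. Tzvetkov. Multi-solitons and related solutions for the water-waves system. \emph{SIAM J. Math. Anal.}, 47:897--954, 2015.
\bibitem{Moser} J. Moser. Finitely many mass points on the line under the influence of an exponential potential -- an integrable system. In \emph{Dynamical Systems, Theory and Applications}, Lecture Notes in Phys. 38, pages 467--497. Springer, 1975.
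\bibitem{N1} D. Nilsson. Internal gravity-capillary solitary waves in finite depth. \emph{Math. Methods Appl. Sci.}, 40:1053--1080, 2017.
\bibitem{N2} D. Nilsson. Three-dimensional internal gravity-capillary waves in finite depth. arXiv:1806.04714, 2018.
\bibitem{Satsuma} J. Satsuma. $N$-soliton solution of the two-dimensional Korteweg--de Vries equation. \emph{J. Phys. Soc. Japan}, 40:286--290, 1976.
\bibitem{Seth} D.~S. Seth. Internal doubly periodic gravity-capillary waves with vorticity. arXiv:2302.14848, 2023.
\bibitem{WP} C. Wang and R. Pawlowicz. Oblique wave-wave interactions of nonlinear near-surface internal waves in the Strait of Georgia. \emph{J. Geophys. Res.}, 117:C06031, 2012.
\end{thebibliography}
\end{document}
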